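\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmpl}[thm]{Example}

\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}

\title[On the growth of Lie algebras]{On the growth of Lie algebras and the complexity of subshifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the inverse problem for the growth of finitely generated Lie algebras over an arbitrary field. Up to asymptotic equivalence, the growth functions of the infinite-dimensional ones are exactly the non-decreasing submultiplicative functions of at least linear growth. These are also the complexity functions of infinite subshifts. The main step is an inequality which replaces submultiplicativity in every Lie algebra.

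We also prove that the exponential growth rate of a finitely generated Lie algebra always exists as a limit. In particular, the $n$-th root of the rank of the $n$-th lower central quotient of a finitely generated group converges.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Bbbk$ be a field, and let $L$ be a Lie algebra over $\Bbbk$ generated by a finite set $X$. The growth function of $L$ measures the span of the short brackets in the generators:
$$
\gamma_L(n)=\dim_\Bbbk \operatorname{Span}\{[x_1,\dots,x_s]\ |\ 1\le s\le n,\ x_i\in X\},\qquad n\in\N=\{1,2,\dots\}.
$$
Here and below, brackets are left-normed. For non-decreasing $f,g\colon\N\to\N$, write $f\preceq g$ if there is $C\in\N$ with $f(n)\le Cg(Cn)$ for all $n$. Call $f$ and $g$ asymptotically equivalent, $f\sim g$, if $f\preceq g\preceq f$. The class of $\gamma_L$ does not depend on $X$, and the inverse problem asks which classes occur.

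The corresponding problem for associative algebras and semigroups was solved by Bell and Zelmanov \cite{BZ}. For the complexity function $p_{\mathcal X}$ of a subshift $\mathcal X$, which counts its factors of each length, it was solved by Greenfeld, Moreira and Zelmanov \cite{GMZ}. An unbounded complexity function $f$ is:
\begin{enumerate}[(i)]
\item Non-decreasing;
\item Submultiplicative: $f(n+m)\le f(n)f(m)$;
\item At least linear: $f(n)\ge n+1$, by \cite{MH}.
\end{enumerate}
Conversely, by \cite[Theorem 1.1]{GMZ}, every $f\colon\N\to\N$ satisfying (i)--(iii) is asymptotically equivalent to the complexity function of a recurrent subshift.

In both settings the basic constraint comes from cutting a word in two. A Lie monomial cannot be cut in this way, and (ii) fails already for the free Lie algebra of rank two. Its growth function has order $2^n/n$, so $\gamma_L(2n)/\gamma_L(n)^2\to\infty$.

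Several partial results are known for Lie algebras. Every growth type of an associative algebra occurs \cite{AA}, and there are further examples of slow or oscillating growth \cite{Pet,SZ}. Recently Greenfeld \cite{Gr} realized every increasing, polynomially bounded function. Using the enveloping algebra, he also found an increasing subexponential function which cannot be realized. The general problem was left open there. Our first result solves it.

\begin{thm}\label{thm:main}
Let $\Bbbk$ be any field, and let $f\colon\N\to\N$ be non-decreasing and unbounded. The following are equivalent:
\begin{enumerate}
\item $f\sim\gamma_L$ for some finitely generated Lie algebra $L$ over $\Bbbk$;
\item $f\sim p_{\mathcal X}$ for some subshift $\mathcal X$;
\item $f$ is asymptotically equivalent to a function satisfying \textup{(i)--(iii)}.
\end{enumerate}
\end{thm}

Notice that the growth of every Lie algebra is thus submultiplicative up to equivalence. It also follows that Bergman's gap between linear and quadratic growth \cite[Theorem 2.5]{KL} accounts for the entire difference between the two classes of algebras: a Lie algebra of at least quadratic growth grows like an associative algebra (Corollary \ref{cor:assoc}). Theorem \ref{thm:fine} gives a complete characterization for the finer equivalence relation with no outer constant.

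The necessity of (3) comes from the following inequality, which holds in every finitely generated Lie algebra for all $k,n\in\N$:
\begin{equation}\label{eq:key}
\gamma_L(kn)-\gamma_L(n)\le \big(2(\gamma_L(3n)-\gamma_L(n))\big)^k .
\end{equation}
To prove it, we view the abelianization of a term of the lower central series as a module over the corresponding nilpotent quotient. Macaulay's classical argument \cite{Mac} gives this module a basis of monomials closed under division, and these monomials can be cut into pieces. For sufficiency we use the framework introduced by Greenfeld \cite{Gr} in the polynomial case: the semidirect product of a monomial module and a Lie subalgebra of a monomial algebra. As in \cite{BZ,Gr}, the monomials are words in which one letter is sparse.

Asymptotic equivalence identifies all exponential functions, so it says nothing about exponential growth rates. For groups, associative algebras and subshifts these rates exist by Fekete's lemma. For a Lie algebra, the Poincar\'e--Birkhoff--Witt (PBW) theorem identifies $\limsup\gamma_L(n)^{1/n}$ with the growth rate of the enveloping algebra $U(L)$ (compare \cite{Sm}). The existence of a limit was proved by F\'elix, Halperin and Thomas \cite{FHT} for graded Lie algebras of finite global dimension and at most exponential growth. We show that finite generation alone suffices.

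\begin{thm}\label{thm:rate}
Let $L$ be an infinite-dimensional Lie algebra over any field, generated by a finite set $X$. Let $\lambda$ be the exponential growth rate of $U(L)$ with respect to $X$. Then
$$
\lim_{n\to\infty}\big(\gamma_L(n)-\gamma_L(n-1)\big)^{1/n}=\lim_{n\to\infty}\gamma_L(n)^{1/n}=\lambda .
$$
\end{thm}

We end the paper with an application to the lower central series of groups.

\section{Growth functions of Lie algebras and their modules}

Call a Lie algebra \emph{standard} if it is graded, $L=\bigoplus_{n\ge1}L_n$, and generated by the finite-dimensional space $L_1$. We put $\ell_n=\dim L_n$ and compute growth with respect to a basis of $L_1$. Thus $\gamma_L(n)=\ell_1+\dots+\ell_n$.

If $L$ is any finitely generated Lie algebra, filtered by the length of brackets, then $\gr L$ is standard and has the same growth function. The algebras $U(L)$ and $U(\gr L)$ also have the same growth function, as one sees by applying the PBW theorem to a basis adapted to the filtration. It therefore suffices to consider standard Lie algebras.

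Since $L_{n+1}=[L_n,L_1]$, an infinite-dimensional standard Lie algebra has $\ell_1\ge2$ and $\ell_n\ge1$ for all $n$. Its growth function is thus increasing (by which we always mean strictly increasing), and $\gamma_L(n)\ge n+1$. Modules are right modules, and $L$ acts on itself by $a\cdot x=[a,x]$.

We begin with the version of Macaulay's argument that we need. For $a=(a_1,\dots,a_q)\in\mathbb Z_{\ge0}^q$, write $|a|=\sum a_j$ and $y^a=y_1^{a_1}\cdots y_q^{a_q}$.

\begin{lem}\label{lem:mac}
Let $\mathfrak g$ be a Lie algebra with basis $y_1,\dots,y_q$, and let $W$ be a $\mathfrak g$-module generated by $c_1,\dots,c_p$. There is a set $O$ of pairs $(i,a)$ such that the family $(c_iy^a)_{(i,a)\in O}$ is a basis of $W$, and such that $(i,a)\in O$ implies $(i,a')\in O$ whenever $0\le a'\le a$ coordinatewise.
\end{lem}

\begin{proof}
Order the pairs $(i,a)$ first by $|a|$, then lexicographically by $a$, and then by $i$. Call $(i,a)$ reducible if $c_iy^a$ lies in the span of the elements corresponding to smaller pairs, and let $O$ consist of the other pairs. The elements $c_iy^a$ span $W$, so those indexed by $O$ form a basis.

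Let $\epsilon_j$ be the $j$-th unit vector. In $U(\mathfrak g)$, the product $y^ay_j$ equals $y^{a+\epsilon_j}$ plus a combination of monomials $y^b$ with $|b|\le|a|$. Moreover, adding $\epsilon_j$ to the exponents preserves the order. Multiplying a reduction of $c_iy^a$ by $y_j$ therefore gives a reduction of $c_iy^{a+\epsilon_j}$. Hence the set of reducible pairs is closed under increasing $a$.
\end{proof}

By a \emph{weight} on a standard Lie algebra we mean a second grading, by non-negative integers, which is compatible with the grading by degree. When a weight is given, `homogeneous' refers to both gradings. Weights will be needed only in Section \ref{sec:rate}.

\begin{lem}\label{lem:cut}
Let $L$ be a standard Lie algebra, possibly with a weight, and let $n,T\in\N$. The Lie algebra $J=\bigoplus_{m>n}L_m$ is generated by a linearly independent set $Z$ of homogeneous elements with the following property. There is an injective assignment $z\mapsto(z_0,\dots,z_r)$ of non-empty tuples of elements of $Z$ to elements of $Z$, such that:
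\begin{enumerate}[(a)]
\item $\deg z_0\le n+T$, and $n+T<\deg z_i\le 2n+T$ for $i\ge1$;
\item $\deg z=\deg z_0+\sum_{i=1}^r(\deg z_i-n-1)$;
\item $\wt z\le\sum_{i=0}^r\wt z_i$, if a weight is given.
\end{enumerate}
In particular, if $T=n$ then $n<\deg z_i\le3n$ for all $i$, and $r+1\le\lfloor(\deg z)/n\rfloor$.
\end{lem}

\begin{proof}
The space $W=J/[J,J]$ is a module over $\mathfrak g=L/J$, generated by the image of $L_{n+1}$. Apply Lemma \ref{lem:mac} to a homogeneous basis of $\mathfrak g$ and to homogeneous generators of $W$ of degree $n+1$. Let $Z$ consist of one homogeneous preimage of each of the resulting basis elements. Then $Z$ is linearly independent, and it generates $J$ by induction on the degree.

Let $z\in Z$ correspond to $(i,a)\in O$. Each $y_j$ has degree at most $n$. Collecting the factors of $y^a$ greedily, we can write $a=a^{(0)}+\dots+a^{(r)}$ with
$$
\deg y^{a^{(0)}}<T,\qquad T\le\deg y^{a^{(j)}}<T+n\quad(1\le j\le r).
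$$
Each pair $(i,a^{(j)})$ belongs to $O$. Let $z_j\in Z$ be the corresponding element. The tuple $(z_0,\dots,z_r)$ determines $i$ and $a$, and hence $z$. Properties (a) and (b) hold because $\deg c_i=n+1$, and (c) holds because $\wt c_i\ge0$. For $T=n$ they give $\deg z>(r+1)n$.
\end{proof}

\begin{prop}\label{prop:key}
Inequality \eqref{eq:key} holds in every finitely generated Lie algebra.
\end{prop}

\begin{proof}
Assume that $L$ is standard, and let $E=\gamma_L(3n)-\gamma_L(n)$. If $E=0$ then $L_m=0$ for all $m>n$, so assume $E\ge1$. Apply Lemma \ref{lem:cut} with $T=n$. At most $E$ elements of $Z$ have degree at most $3n$.

If $\lfloor(\deg z)/n\rfloor=i$, extend the tuple of $z$ to length $i$ by appending copies of $z_0$. By (a), the original tuple can be recovered from the extended one. Hence there are at most $E^i$ such elements $z\in Z$.

The space $L_{n+1}\oplus\dots\oplus L_{kn}$ is spanned by the brackets $[z^{(1)},\dots,z^{(s)}]$ of elements of $Z$ which have degree at most $kn$. The numbers $i_\nu=\lfloor(\deg z^{(\nu)})/n\rfloor$ are positive, and their sum is at most $k$. There are fewer than $2^k$ such sequences $(i_1,\dots,i_s)$, and each accounts for at most $E^k$ brackets.
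\end{proof}

\begin{cor}\label{cor:sub}
If $L$ is finitely generated and infinite-dimensional, then $\gamma_L\sim f$ for some $f$ satisfying \textup{(i)--(iii)}.
\end{cor}

\begin{proof}
Write $\gamma=\gamma_L$. By \eqref{eq:key}, $\gamma(kn')\le\gamma(3n')^{3k}$ for all $k,n'\in\N$. Given $m\ge n\ge3$, take $n'=\lfloor n/3\rfloor\ge n/5$ and $k=\lceil m/n'\rceil\le 6m/n$. This gives
\begin{equation}\label{eq:18}
\gamma(m)\le\gamma(n)^{18m/n}\qquad(m\ge n\ge3).
\end{equation}
Define
$$
f(n)=\min\{\gamma(n_1)\cdots\gamma(n_s)\ |\ s\ge1,\ n_i\ge3,\ n_1+\dots+n_s\ge n\}.
$$
This function is non-decreasing and submultiplicative, and $f(n)\le\gamma(3n)$. It satisfies (iii) since $\gamma(n_i)\ge n_i+1$.

Finally, we show that $f(18m)\ge\gamma(m)$. Let $n_1+\dots+n_s\ge18m$ with all $n_i\ge3$. If some $n_i\ge m$, then clearly $\prod\gamma(n_i)\ge\gamma(m)$. Otherwise \eqref{eq:18} gives $\gamma(n_i)\ge\gamma(m)^{n_i/(18m)}$ for every $i$, and the same conclusion follows.
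\end{proof}

Write $F\approx G$ if $F(n)\le G(Cn)$ and $G(n)\le F(Cn)$ for some $C\in\N$ and all $n$. The realization part of Theorem \ref{thm:main} will be deduced from the following characterization for this finer relation.

\begin{thm}[A refinement of Theorem \ref{thm:main}]\label{thm:fine}
Let $\Bbbk$ be any field, and let $F\colon\N\to\N$ be increasing. Then $F\approx\gamma_L$ for some finitely generated Lie algebra $L$ over $\Bbbk$ if and only if there is an integer $C\ge2$ such that
\begin{equation}\label{eq:star}
F(kn)-F(n)\le\big(F(Cn)-F(n)\big)^{Ck}\qquad\text{for all } k,n\in\N.
\end{equation}
\end{thm}

Every increasing, polynomially bounded function satisfies \eqref{eq:star}, because $F(Cn)-F(n)\ge(C-1)n$. Thus Theorem \ref{thm:fine} contains the realization theorem for Lie algebras from \cite{Gr}. The next example shows that non-realizable functions appear immediately beyond the polynomial range.

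\begin{exmpl}
Let $g$ be non-decreasing, with $\log g(n)/\log n\to\infty$. Choose integers $2\le N_2<N_3<\cdots$ such that $\sum_{2\le j<k}N_j^{j^3}\le N_k$ and $2N_k^{k^3}\le g(N_k)$. Put
$$
F(n)=n+\sum_{k\ge2,\ k^2N_k\le n}N_k^{k^3}.
$$
Then $F$ is increasing and $F(n)\le n+g(n)$. Suppose that $F\sim f$, with constant $C$, for a submultiplicative $f$. For $k^2>C$ we have $F(CN_k)\le(C+1)N_k$, so
$$
N_k^{k^3}\le F(k^2N_k)\le Cf(N_k)^{Ck^2}\le C\big(C(C+1)N_k\big)^{Ck^2}.
$$
This is false for large $k$. By Corollary \ref{cor:sub}, $F$ is not asymptotically equivalent to the growth function of any Lie algebra.
\end{exmpl}

\section{Construction}\label{sec:construction}

Let $F$ be increasing and satisfy \eqref{eq:star}. Enlarging $C$, we may assume that $C\ge5$. For $k\ge0$ put
$$
n_k=C^k,\qquad \delta_k=F(n_{k+1})-F(n_k),\qquad \rho_k=\frac{\log\delta_k}{n_k},
$$
where logarithms are natural. Notice that $\delta_k\ge4n_k$. For $j\le k$, condition \eqref{eq:star} gives $\delta_k\le F(n_{k+1})-F(n_j)\le\delta_j^{C^2n_k/n_j}$. In other words,
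\begin{equation}\label{eq:rho}
\rho_k\le C^2\rho_j\qquad(j\le k).
\end{equation}
Our aim is a Lie algebra which, apart from a subspace of linear growth, has exactly $\delta_k$ basis elements of degree comparable to $n_k$, for each $k$.

\medskip
\noindent\textit{The gaps.}
Let $d_k$ be the least integer $d\ge3$ such that
\begin{equation}\label{eq:d}
\frac{\log d}{d}\le\frac1{12}\min_{j\le k}\rho_j .
\end{equation}
The sequence $(d_k)$ is non-decreasing. Put $r_k=\lceil\log\delta_k/\log d_k\rceil$.

\begin{lem}\label{lem:D}
There is an integer $D\ge2$ such that $2d_k(r_k+1)\le Dn_k$ for all $k$.
\end{lem}

\begin{proof}
There is $c>0$ such that $(\log d_k)/d_k\ge c\rho_k$ for all $k$. Indeed, if $d_k>3$, then minimality and \eqref{eq:rho} give
$$
\frac{\log d_k}{d_k}\ge\frac{\log(d_k-1)}{2(d_k-1)}\ge\frac{\rho_k}{24C^2}.
$$
If $d_k=3$, we use $\rho_k\le C^2\rho_0$ instead. It follows that $d_k\log\delta_k/\log d_k\le n_k/c$, so $2d_k(r_k+1)\le4d_k+2n_k/c$.

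It remains to bound $\theta=d_k/n_k$. If $\theta\ge1$, then
$$
\theta\le\frac{\log\theta+\log n_k}{c\log\delta_k}\le\frac{\log\theta+1}{c},
$$
which bounds $\theta$ in terms of $c$.
\end{proof}

\noindent\textit{The words.}
We work over the alphabet $\{x,y\}$. A \emph{$k$-core} is a word of the form
$$
y\,x^{a_1}y\,x^{a_2}y\cdots x^{a_s}y,\qquad 0\le s\le r_k,\quad d_k\le a_i<2d_k .
$$
There are at least $d_k^{r_k}\ge\delta_k$ of them. List them in non-decreasing order of $s$, and let $\mathcal W_k$ consist of the first
$$
1+\Big\lfloor\frac{\delta_k}{4Dn_kd_k}\Big\rfloor
$$
words in the list. Then $y\in\mathcal W_k$. Moreover, if a factor of a word from $\mathcal W_k$ begins and ends with $y$, then it belongs to $\mathcal W_k$. Now let
$$
P_k=\{x^iwx^j\ |\ n_k\le i<2n_k,\ w\in\mathcal W_k,\ 0\le j<2d_k\}.
$$
The sets $P_k$ are pairwise disjoint, and each prefix of a word from $P_k$ is either a power of $x$ or a word from $P_k$. By the choice of $\mathcal W_k$ and by Lemma \ref{lem:D},
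\begin{equation}\label{eq:P}
|P_k|=2n_kd_k|\mathcal W_k|\ge\frac{\delta_k}{2D},\qquad n_k<|v|\le(D+2)n_k\quad\text{for all } v\in P_k .
\end{equation}

\medskip
\noindent\textit{The algebra.}
Let $\mathcal H$ be the set of all factors of words from $\bigcup_kP_k$. Let $A$ be the quotient of $\Bbbk\langle x,y\rangle$ by the span of the words outside $\mathcal H$, so that $\mathcal H$ is a basis of $A$. Let $H$ be the Lie subalgebra of $A$ generated by $x$ and $y$.

List each $P_k$ in non-decreasing order of length. For $1\le\nu\le2D$, let $P_{k,\nu}$ be an initial segment of this list, whose size will be fixed in the next section. The set
$$
S_\nu=\{1,x,x^2,\dots\}\cup\bigcup_{k\ge0}P_{k,\nu}\subseteq\mathcal H
$$
is closed under taking prefixes, so $\mathcal H\setminus S_\nu$ spans a right ideal of $A$. The quotient is a cyclic module $M_\nu=e_\nu A$ with basis $\{e_\nu v\ |\ v\in S_\nu\}$. Put $M=\bigoplus_\nu M_\nu$ and
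$$
L=H\oplus M,\qquad [(h,m),(h',m')]=([h,h'],\,mh'-m'h).
$$
Give the words in $A$ their length as degree, and give $e_\nu v$ degree $|v|+1$. Then $L$ is an infinite-dimensional standard Lie algebra, generated by $x,y,e_1,\dots,e_{2D}$.

\begin{exmpl}
For $F(n)=\lfloor n^{3/2}\rfloor$, the gap $d_k$ has order $n_k$ and $\delta_k$ has order $n_k^{3/2}$. Hence $\mathcal W_k=\{y\}$ for large $k$, and $H$ has linear growth. For $F(n)=2^n$, the gaps are bounded and $r_k$ has order $n_k$.
\end{exmpl}

\section{Properties and growth of $L$}

Let $\mathcal H_2$ be the set of words in $\mathcal H$ in which $y$ occurs at least twice. The main point is that the words introduced at later stages have few short factors in $\mathcal H_2$.

\begin{lem}\label{lem:bins}
There is a partition $\mathcal H_2=\bigsqcup_{k\ge0}B_k$ such that $|B_k|\le\delta_k$, and $n_k/C<|v|\le(D+2)n_k$ for all $v\in B_k$.
\end{lem}

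\begin{proof}
For $v\in\mathcal H_2$, let $k(v)$ be the least $k$ with $|v|\le n_k$. Let $k'(v)$ be the least $k$ such that $v$ is a factor of a word from $P_k$. Put $v$ in $B_k$ for $k=\min\{k(v),k'(v)\}$. The bounds on $|v|$ follow from the definition of $k(v)$ and from \eqref{eq:P}. We count the two kinds of words in $B_k$ separately.

Suppose that $k'(v)=k$. Then $v=x^iwx^j$, where $w\in\mathcal W_k\setminus\{y\}$, $j<2d_k$ and $i<\max\{2n_k,2d_k\}\le Dn_k$. The number of such words is at most
$$
2Dn_kd_k(|\mathcal W_k|-1)\le\delta_k/2.
$$

Suppose that $k(v)=k<k'(v)$, and write $n=n_k$ and $d=d_k$. Then $|v|\le n$. Since $d_{k'(v)}\ge d$, any two occurrences of $y$ in $v$ are separated by at least $d$ letters. In particular, such words exist only if $n>d$. Cut $v$ into at most $\lceil n/d\rceil\le2n/d$ blocks of length $d$, the last of which may be shorter. Each block contains at most one $y$. Using Bernoulli's inequality $n\le(d+1)^{n/d}$ and \eqref{eq:d}, we find that the number of such words is at most
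$$
n(d+1)^{2n/d}\le(d+1)^{3n/d}\le d^{6n/d}\le e^{n\rho_k/2}=\sqrt{\delta_k}\le\delta_k/2 .
$$
Altogether $|B_k|\le\delta_k$.
\end{proof}

\begin{lem}\label{lem:growth}
The sets $P_{k,\nu}$ can be chosen so that $\gamma_L\approx F$.
\end{lem}

\begin{proof}
The algebra $H$ is graded both by length and by the number of occurrences of $y$. Its part with at most one $y$ is spanned by $x$ and the brackets $[y,x,\dots,x]$. The remaining part, $H'$, lies in the span of $\mathcal H_2$. We can therefore choose a subset $B\subseteq\mathcal H_2$ which contains exactly $\dim H'_n$ words of each length $n$.

Let $b_k=|B\cap B_k|$, so that $0\le b_k\le\delta_k$. These numbers do not depend on the sets $P_{k,\nu}$. By \eqref{eq:P} we can choose the latter so that
$$
\sum_{\nu=1}^{2D}|P_{k,\nu}|=\delta_k-b_k .
$$
A homogeneous basis of $L$ now consists of at most $2D+2$ elements in each degree, together with exactly $\delta_k$ further elements for each $k\ge0$, whose degrees lie in $(n_k/C,(D+3)n_k]$. Since $\delta_0+\dots+\delta_k=F(n_{k+1})-F(1)$, we obtain
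$$
F(n_{k+1})-F(1)\le\gamma_L((D+3)n_k),\qquad\gamma_L(n_k)\le F(n_{k+1})+(2D+2)n_k .
$$
Choosing $k$ with $n_k\le n<n_{k+1}$, we get
$$
F(n)\le\gamma_L((D+3)n)+F(1),\qquad\gamma_L(n)\le F(C^2n)+(2D+2)Cn .
$$
Every increasing function $G\colon\N\to\N$ satisfies $G(n)+a\le G(n+a)$. Applying this to $\gamma_L$ and to $F$ gives $\gamma_L\approx F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fine}]
Sufficiency is Lemma \ref{lem:growth}. Conversely, suppose that $F(n)\le\gamma(Kn)$ and $\gamma(n)\le F(Kn)$ for all $n$, where $\gamma$ is the growth function of a Lie algebra. Let $E=F(3K^2n)-F(n)\ge2$. Both $\gamma(3Kn)-\gamma(Kn)$ and $\gamma(Kn)-F(n)$ are at most $E$. By Proposition \ref{prop:key},
$$
F(kn)-F(n)\le\gamma(kKn)-\gamma(Kn)+E\le(2E)^k+E\le E^{3k}.
$$
This gives \eqref{eq:star} with $C=3K^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The equivalence of (2) and (3) is the result of \cite{GMZ} quoted in the introduction, and (1) implies (3) by Corollary \ref{cor:sub}. Let $f$ satisfy (i)--(iii), and put
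$$
F(n)=f(n)+n+\sum_{j\ge0,\ 2^j\le n}\Big\lceil\sqrt{f(2^j)}\,\Big\rceil .
$$
This function is increasing. The last sum is at most $2(1+\log_2n)\sqrt{f(n)}$, so (iii) gives $f\le F\le Kf$ for some $K\in\N$. The interval $(n,2n]$ contains a power of two, so $F(2n)-F(n)\ge\sqrt{f(n)}$. Since $f(n)\ge2$, it follows that
$$
F(kn)\le Kf(n)^k\le f(n)^{Kk}\le\big(F(2n)-F(n)\big)^{2Kk}.
$$
Hence $F$ satisfies \eqref{eq:star} with $C=2K$. Theorem \ref{thm:fine} provides a Lie algebra with $\gamma_L\approx F\sim f$.
\end{proof}

\begin{cor}\label{cor:assoc}
Let $\gamma$ be the growth function of a finitely generated Lie algebra, and suppose that $\gamma(n)\succeq n^2$. Then $\gamma$ is asymptotically equivalent to the growth function of a finitely generated associative algebra.
\end{cor}

\begin{proof}
By Theorem \ref{thm:fine}, we can apply the construction to $F=\gamma$. Let $A_+$ be the positive-degree part of $A$. Give $R=A_+\oplus M$ the associative product $(a,m)(a',m')=(aa',ma')$. Then $R$ is generated in degree one and contains $L$ as a graded subspace, so its growth is at least that of $L$.

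There are $O(n^2)$ words of length at most $n$ containing at most one $y$. By Lemma \ref{lem:bins}, $\mathcal H_2$ contains at most $F(C^2n)$ words of length at most $n$. The growth function of $R$ is thus at most $\gamma_L(n)+F(C^2n)+O(n^2)\preceq\gamma(n)$.
\end{proof}

\section{Exponential growth rates}\label{sec:rate}

In this section we prove Theorem \ref{thm:rate}. Let $L$ be an arbitrary infinite-dimensional standard Lie algebra, and let $X$ be a basis of $L_1$. Write $U=U(L)=\bigoplus_{n\ge0}U_n$ and $u_n=\dim U_n$. The sequence $(u_n)$ is submultiplicative, so
$$
\lambda=\lim_{n\to\infty} u_n^{1/n}=\inf_{n\ge1} u_n^{1/n},\qquad 1\le\lambda\le\ell_1 .
$$
We have $L_{m+b}=L_m\cdot U_b$. Together with the PBW theorem, this gives
\begin{equation}\label{eq:basic}
\ell_{m+b}\le\ell_mu_b,\qquad 1\le\ell_n\le u_n,\qquad\sum_{n\ge0}u_nt^n=\prod_{n\ge1}(1-t^n)^{-\ell_n}.
\end{equation}

\subsection{Proof strategy}
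Suppose that $\ell_N$ is smaller than $\lambda^N$ by an exponential factor, for some large $N$. We would like to use Lemma \ref{lem:cut}, with $n=N$, to repeat this deficit along every long bracket, and so lower the growth rate. However, every piece $z_i$ repeats a generator of degree $N+1$, which costs a factor $\lambda^{N+1}$. This may exceed the deficit.

We therefore amplify the deficit first. Lemma \ref{lem:amplify} shows that it nearly doubles, on the logarithmic scale, when the degree is multiplied by a large constant. After a bounded number of such steps it outweighs $\lambda^{N+1}$.

\subsection{Auxiliary lemmas}

\begin{lem}\label{lem:weight}
Let $\mathfrak g$ be a standard Lie algebra with a weight, and let $n\in\N$ and $w>0$. Suppose that all non-zero homogeneous elements of degree at most $3n$ have weight less than $w$. Then all non-zero homogeneous elements of degree $m>n$ have weight less than $mw/n$.
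\end{lem}

\begin{proof}
Apply Lemma \ref{lem:cut} with $T=n$. For $z\in Z$ we have $\wt z\le\sum\wt z_i<(r+1)w\le(\deg z)w/n$. The claim follows, since $Z$ generates $\bigoplus_{m>n}\mathfrak g_m$ and both degree and weight are additive.
\end{proof}

\begin{lem}\label{lem:amplify}
For all integers $m>n\ge1$ and $b\ge1$,
$$
\ell_{m+b}\le\ell_m\sum_{s=1}^{3n}\ \sum_{bn/m\le j\le b}\ell_1^{\,s}\binom{j+s-1}{s-1}\,\ell_{s+j}\,u_{b-j}.
$$
\end{lem}

\begin{proof}
Recall that $U$ has a coassociative and cocommutative coproduct, in which the elements of $L$ are primitive. For non-negative integers $b_1,\dots,b_r$, let
$$
\Delta_{b_1,\dots,b_r}\colon U_{b_1+\dots+b_r}\to U_{b_1}\otimes\dots\otimes U_{b_r}
$$
be the corresponding component of the iterated coproduct.

Put $w=bn/m$. Let $1\le s\le3n$, let $x_1,\dots,x_s\in X$, and let $j_1,\dots,j_s\ge0$ be integers whose sum $j$ satisfies $w\le j\le b$. To these data we attach a linear map
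$$
\Phi\colon U_b\to L_{s+j}\otimes U_{b-j},
$$
namely $\Delta_{j_1,\dots,j_s,b-j}$ followed by
$$
\xi_1\otimes\dots\otimes\xi_s\otimes\eta\mapsto[x_1\cdot\xi_1,\dots,x_s\cdot\xi_s]\otimes\eta .
$$
The codimension of the common kernel of all these maps is at most the double sum in the statement. Since $L_{m+b}=L_m\cdot U_b$, it suffices to prove that every $\xi$ in this common kernel annihilates $L_m$.

Let $x_1,\dots,x_m\in X$. Since $L$ acts on itself by derivations, the element $[x_1,\dots,x_m]\cdot\xi$ is the sum, over all $(b_1,\dots,b_m)$ with $\sum b_i=b$, of the elements
\begin{equation}\label{eq:term}
\sum[x_1\cdot\xi_1,\dots,x_m\cdot\xi_m],\qquad\text{where }\ \Delta_{b_1,\dots,b_m}(\xi)=\sum\xi_1\otimes\dots\otimes\xi_m .
\end{equation}
Fix $(b_1,\dots,b_m)$. We show that \eqref{eq:term} vanishes.

Let $\mathfrak f$ be the free Lie algebra on $t_1,\dots,t_m$, where $t_i$ has degree $1$ and weight $b_i$. Let $I$ be the ideal generated by the left-normed monomials of degree at most $3n$ and weight at least $w$. It is spanned by the left-normed monomials which have such a monomial as an initial segment. The element $[t_1,\dots,t_m]$ has weight $b=mw/n$. By Lemma \ref{lem:weight}, applied to $\mathfrak f/I$, it belongs to $I$. Taking multilinear parts, we obtain an identity
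\begin{equation}\label{eq:identity}
[t_1,\dots,t_m]=\sum_\sigma c_\sigma[t_{\sigma(1)},\dots,t_{\sigma(m)}],\qquad c_\sigma\in\Bbbk,
\end{equation}
in which each permutation $\sigma$ satisfies $b_{\sigma(1)}+\dots+b_{\sigma(s)}\ge w$ for some $s\le\min\{3n,m\}$.

Substitute $t_i=x_i\cdot\xi_i$ in \eqref{eq:identity} and sum as in \eqref{eq:term}. By cocommutativity, the term of $\sigma$ becomes $c_\sigma$ times
$$
\sum[x_{\sigma(1)}\cdot\zeta_1,\dots,x_{\sigma(m)}\cdot\zeta_m],\qquad\text{where }\ \Delta_{b_{\sigma(1)},\dots,b_{\sigma(m)}}(\xi)=\sum\zeta_1\otimes\dots\otimes\zeta_m .
$$
Let $\Phi$ be the map attached to $x_{\sigma(1)},\dots,x_{\sigma(s)}$ and $b_{\sigma(1)},\dots,b_{\sigma(s)}$. By coassociativity, the last sum is the image of $\Phi(\xi)$ under the linear map
$$
a\otimes\eta\mapsto\sum[a,\,x_{\sigma(s+1)}\cdot\eta_{s+1},\dots,x_{\sigma(m)}\cdot\eta_m],
$$
where $\Delta_{b_{\sigma(s+1)},\dots,b_{\sigma(m)}}(\eta)=\sum\eta_{s+1}\otimes\dots\otimes\eta_m$. (If $s=m$, then $\eta$ is a scalar and the map is $a\otimes\eta\mapsto\eta a$.) Since $\Phi(\xi)=0$, every term vanishes.
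\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
It suffices to prove that $\ell_n^{1/n}\to\lambda$, since the statement about $\gamma_L$ then follows by summation. By \eqref{eq:basic} we have $\limsup\ell_n^{1/n}\le\lambda$, and we may assume that $\lambda>1$. Put
$$
p_n=\ell_n\lambda^{-n},\qquad q_n=u_n\lambda^{-n}.
$$
Then $q_n\ge1$, $\max_{j\le n}q_j=e^{o(n)}$ and $p_{m+b}\le p_mq_b$.

Assume to the contrary that $p_N\le e^{-\delta N}$ for some $\delta>0$ and all $N$ in an infinite set $\mathcal N$. From now on, $N$ tends to infinity within $\mathcal N$. Say that a number $\theta>0$ is \emph{attained at} $K\in\N$ if $p_{KN}\le e^{-\theta N+o(N)}$. In that case, the inequality $p_{m+b}\le p_mq_b$ shows that for every fixed $K'\ge K$,
\begin{equation}\label{eq:window}
\max_{KN\le i\le K'N}p_i\le e^{-\theta N+o(N)} .
\end{equation}
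By assumption, $\delta$ is attained at $1$.

\medskip
\noindent\emph{Amplification.}
Suppose that $\theta$ is attained at $K$. We show that $3\theta/2$ is attained at $(r+1)K$ for every sufficiently large integer $r$. Apply Lemma \ref{lem:amplify} with
$$
m=KN,\qquad n=\lceil m/r\rceil,\qquad b=rm .
$$
Then $bn/m\ge m$, so all the indices $s+j$ which occur lie in $[m,(r+3)m]$. By \eqref{eq:window},
$$
\ell_{s+j}u_{b-j}\lambda^{-b}=\lambda^sp_{s+j}q_{b-j}\le\ell_1^{\,s}e^{-\theta N+o(N)}
$$
uniformly in $s$ and $j$. Furthermore, since $b\le r^2n$,
$$
\sum_{j=0}^b\binom{j+s-1}{s-1}=\binom{b+s}{s}\le\binom{b+3n}{3n}\le\big(e(r^2+1)\big)^{3n}.
$$
Dividing the inequality of Lemma \ref{lem:amplify} by $\lambda^{m+b}$, we get
$$
p_{(r+1)KN}\le3n\big(e(r^2+1)\ell_1^2\big)^{3n}e^{-2\theta N+o(N)}=e^{-(2\theta-\varepsilon_r)N+o(N)},
$$
where $\varepsilon_r=\frac{3K}{r}\log\big(e(r^2+1)\ell_1^2\big)$. For large $r$ we have $\varepsilon_r\le\theta/2$, as required.

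Starting from $\delta$ and repeating this step finitely many times, we find a number $\theta>\log\lambda$ which is attained at some $K$.

\medskip
\noindent\emph{Convergence of the Hilbert series.}
For this $K$, define
$$
\alpha(t)=\sum_{N<i\le(K+1)N}\ell_it^i,\qquad\beta(t)=t^{-N-1}\sum_{(K+1)N<i\le(K+2)N}\ell_it^i .
$$
Applying \eqref{eq:window} to $\delta$ and to $\theta$, we get
$$
\alpha(1/\lambda)\le e^{-\delta N+o(N)},\qquad\beta(1/\lambda)\le e^{(\log\lambda-\theta)N+o(N)}.
$$
Fix $N\in\mathcal N$ for which both values are less than $1/2$. By continuity, there is $t\in(1/\lambda,1)$ with $\alpha(t)<1/2$ and $\beta(t)<1/2$.

Apply Lemma \ref{lem:cut} with $n=N$ and $T=KN$. The set $Z$ has at most $\ell_i$ elements of degree $i$. By (a), (b) and the injectivity of the assignment,
$$
\omega:=\sum_{z\in Z}t^{\deg z}\le\alpha(t)\sum_{r\ge0}\beta(t)^r<1 .
$$
The space $\bigoplus_{i>N}L_i$ is spanned by left-normed brackets of elements of $Z$. Hence
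$$
\sum_{i>N}\ell_it^i\le\sum_{s\ge1}\omega^s<\infty .
$$
As $t<1$, the product in \eqref{eq:basic} converges at $t$. This is impossible, since $u_nt^n\ge(\lambda t)^n\to\infty$.
\end{proof}

We finish with the application to groups. Let $G=G_1\ge G_2\ge\cdots$ be the lower central series of a group $G$.

\begin{cor}
Let $G$ be a finitely generated group, let $\Bbbk$ be a field, and put $r_n=\dim_\Bbbk\big((G_n/G_{n+1})\otimes_{\mathbb Z}\Bbbk\big)$. Then the sequence $r_n^{1/n}$ converges. Moreover, the function $n\mapsto r_1+\dots+r_n$ is either bounded or asymptotically equivalent to the complexity function of a subshift. For $\Bbbk=\mathbb Q$, this function is the Hirsch length of $G/G_{n+1}$.
\end{cor}

\begin{proof}
The group commutator makes $\bigoplus_{n\ge1}(G_n/G_{n+1})\otimes_{\mathbb Z}\Bbbk$ a standard Lie algebra with $\ell_n=r_n$. If it is finite-dimensional, then $r_n=0$ for large $n$. Otherwise, apply Theorems \ref{thm:main} and \ref{thm:rate}.
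\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} A.~Alahmadi, F.~Alharthi, \emph{Growth functions of Lie algebras associated with associative algebras}, as cited in \cite{Gr}.

\bibitem{BZ} J.~Bell, E.~Zelmanov, \emph{On the growth of algebras, semigroups, and hereditary languages}, Invent. Math. 224 (2021), 683--697.

\bibitem{FHT} Y.~F\'elix, S.~Halperin, J.-C.~Thomas, \emph{Exponential growth of Lie algebras of finite global dimension}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem{Gr} B.~Greenfeld, \emph{On the growth of Lie algebras and Jordan algebras}, arXiv:2609.12852.

\bibitem{GMZ} B.~Greenfeld, C.~G.~Moreira, E.~Zelmanov, \emph{On the complexity of subshifts and infinite words}, arXiv:2408.03403.

\bibitem{KL} G.~Krause, T.~Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}, revised edition, Graduate Studies in Mathematics 22, Amer. Math. Soc., 2000.

\bibitem{Mac} F.~S.~Macaulay, \emph{Some properties of enumeration in the theory of modular systems}, Proc. London Math. Soc. 26 (1927), 531--555.

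\bibitem{MH} M.~Morse, G.~A.~Hedlund, \emph{Symbolic dynamics}, Amer. J. Math. 60 (1938), 815--866.

\bibitem{Pet} V.~Petrogradsky, \emph{Nil restricted Lie algebras of oscillating intermediate growth}, J. Algebra 588 (2021).

\bibitem{SZ} I.~Shestakov, E.~Zelmanov, \emph{Some examples of nil Lie algebras}, J. Eur. Math. Soc. 10 (2008), 391--398.

\bibitem{Sm} M.~K.~Smith, \emph{Universal enveloping algebras with subexponential but not polynomially bounded growth}, Proc. Amer. Math. Soc. 60 (1976), 22--24.

\end{thebibliography}

\end{document}
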